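\documentclass{revtex4}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Type I Blow Up Without the ODE Profile for the Energy Critical Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct real, radial, discretely self--similar solutions of the focusing energy critical wave equation in all sufficiently high dimensions. They exist on the whole space up to the blow up time and have locally finite energy across the lightcone. Truncation yields finite energy solutions that blow up at a single point, with diverging energy norm, but approach neither the ODE solution nor any other self--similar solution. The same holds for slightly subcritical powers. Thus, the Giga--Kohn classification of subcritical blow up does not carry over from the heat equation to the wave equation.
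\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The focusing wave equation
\begin{equation}
\label{eq_nlw}
u_{tt}-\Delta u=|u|^{p-1}u, \qquad x\in\mathbb{R}^d,
\end{equation}
has the spatially homogeneous solution $\kappa(T-t)^{-\alpha}$, where $\alpha:=\frac{2}{p-1}$ and $\kappa:=[\alpha(\alpha+1)]^{\alpha/2}$. A central question is to what extent this ODE solution governs singularity formation. Numerics indicate that it describes generic blow up (Ref.~\onlinecite{BCT}). Donninger proved its radial linear stability for $d=3$ by means of similarity coordinates (Ref.~\onlinecite{Don}). Nonlinear stability is now known for all $d$ and $p$ (Ref.~\onlinecite{Ost}), and in the energy space for the radial critical problem with $d=3$ (Ref.~\onlinecite{Don2}).

One may hope for a statement about all data. For the semilinear heat equation with $p<\frac{d+2}{d-2}$, every blow up point has the ODE profile (Refs.~\onlinecite{GK,GMS}). For Eq.~(\ref{eq_nlw}) with $d=1$, the same holds at the first blow up time by work of Merle and Zaag (Ref.~\onlinecite{MZ2}). Their Lyapunov functional is available up to the conformal power $\frac{d+3}{d-1}$ (Ref.~\onlinecite{MZ1}). Ref.~\onlinecite{Kaabi} gives a recent account of what is known above that power.

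At the energy critical power $p=\frac{d+2}{d-2}$, blow up is said to be of type I if the energy norm tends to infinity and of type II if it stays bounded. Duyckaerts, Kenig and Merle showed that these are the only possibilities for radial solutions with $d=3$, and that type II solutions decompose into solitons (Ref.~\onlinecite{DKM}). Kenig and Merle had excluded compact self--similar blow up with bounded norm (Ref.~\onlinecite{KM}). Much less is known about type I blow up, see Ref.~\onlinecite{KW}. The natural completion of the picture would be that it always has the ODE profile. We show that this is false.

By a solution we mean a distributional solution such that $(u,u_t)$ is continuous in $H^1\times L^2$ and $|u|^{p-1}\in L^{(d+1)/2}_{t,x}$ on compact time intervals. It is determined by its data, see Sec.~\ref{sec_end}. For the critical power, uniqueness holds even without the last condition (Ref.~\onlinecite{BCLPZ}). We set
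$$ \eta:=2\alpha+2-d, $$
so $\eta=0$ is the critical case and $\eta>0$ is subcritical.

\begin{theorem}
\label{thm}
Let $d$ be sufficiently large and $0\leq\eta\leq e^{-d}$. Then there exist $\omega,z_0>0$ and a real radial function $u^*$ that satisfies Eq.~(\ref{eq_nlw}) on $\{t<z_0|x|\}$, with $(u^*,u^*_t)\in C((-\infty,0),H^1_\mathrm{loc}\times L^2_\mathrm{loc})$, such that the following holds.
\begin{enumerate}
\item We have $|u^*|\leq C_{d,p}|x|^{-\alpha}$ and $u^*(\lambda t,\lambda x)=\lambda^{-\alpha}u^*(t,x)$ for $\lambda=e^{2\pi/\omega}$.
\item The profile $|t|^\alpha u^*(t,|t|y)$, $|y|<1$, is periodic and not constant in $\log|t|$. It changes sign for every $t<0$.
\item There are compactly supported radial data in $H^1\times L^2$ at $t=-1$ whose solution $u$ exists on $[-1,0)$, equals $u^*$ for $|x|\leq 1$, and extends past $t=0$ near every $x\neq 0$. Moreover, $\|\nabla_{t,x}u(t)\|_{L^2}^2$ is comparable to $\int_{|t|}^2r^{-1-\eta}dr$.
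\end{enumerate}
\end{theorem}

In the critical case, $u$ is therefore a type I blow up solution whose energy norm grows like $|\log|t||^{1/2}$. Its only singularity at the blow up time has no self--similar profile, and no sequence of rescalings converges to the ODE solution or to a Lorentz transform of it.

Two requirements make the construction delicate. The first is local finiteness of the energy across the lightcone, which perturbative constructions of self--similar solutions as in Ref.~\onlinecite{Pl} do not provide. The second is existence outside the lightcone up to $t=0$. For instance, the excited self--similar solutions of the cubic equation are singular there (Ref.~\onlinecite{BBMW}). We do not obtain smooth data, low dimensions or an explicit bound on $d$. We expect $u^*$ to be unstable, so the theorem says nothing against the conjecture on generic data.

Discrete self--similarity was discovered by Choptuik in gravitational collapse (Ref.~\onlinecite{Chop}). The closest rigorous constructions known to us concern supercritical defocusing equations. They are due to Tao for systems (Ref.~\onlinecite{Tao}) and, with computer assistance, to Cadiot, Ionescu and Palasek for the scalar equation (Ref.~\onlinecite{CIP}); see also Ref.~\onlinecite{SWZ}. As in Ref.~\onlinecite{CIP}, we use Fourier series in the scaling variable and select the regular branch at the lightcone. Our large parameter is the dimension.

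The mechanism is as follows. For large $d$ the nonlinearity is almost logarithmic and the ODE solution looks like a Gaussian soliton (cf.~Ref.~\onlinecite{BM}) centered on the lightcone. We place a second soliton of opposite sign inside the cone. It forms a cavity in which waves are amplified, and we tune the frequency so that amplification and leakage balance. Energy conservation then fixes the amplitude of the wave. It also forces the mean of the solution on the lightcone to lie slightly below the ODE value. Outside the cone this second order effect dominates the oscillation and delays the blow up. The tools are classical: the multiplier of Morawetz (Ref.~\onlinecite{Mor}), the Liouville--Green method (Ref.~\onlinecite{Olver}), the Brouwer degree, and comparison through a positive fundamental solution as in Ref.~\onlinecite{CF}.

\subsection{Notations}
For a function $h$ of period $2\pi/\omega$ in $\tau$ we denote by $\av{h}$ its mean and by $h_j$ its Fourier coefficients, and we set $\|h\|^2:=\av{|h|^2}$. Our functions are real, so it suffices to estimate $h_j$ for $j\geq0$. Until Sec.~\ref{sec_end}, the letters $c,C$ and the symbols $\lesssim$, $\asymp$, $O$ refer to absolute positive constants. The symbol $o(1)$ refers to $d\to\infty$ and is uniform in all other parameters. We always assume that $d$ is large.

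\section{The Equation in Similarity Coordinates}

\subsection{Similarity Coordinates}
We set $r=|x|$, $\tau:=\log r$, $z:=-t/r$ and $u=\kappa r^{-\alpha}g(\tau,z)$. Then Eq.~(\ref{eq_nlw}) reads
\begin{equation}
\label{eq_g}
(z^2-1)g_{zz}+(1+\eta)zg_z-2zg_{z\tau}+g_{\tau\tau}-\eta g_\tau+\alpha f(g)=0,
\end{equation}
where
$$ f(g):=(\alpha+1)|g|^{2/\alpha}g-(\alpha-\eta)g,\qquad F(g):=\int_0^gf . $$
The backward lightcone is $z=1$ and the ODE solution is $g=z^{-\alpha}$. We look for solutions of period $2\pi/\omega$ in $\tau$. With $\gamma:=\frac{1-\eta}{2}$ and $\psi:=r^\gamma g$, an equivalent form is
\begin{equation}
\label{eq_psi}
\psi_{tt}-\psi_{rr}=r^{\gamma-2}N(g),\qquad N(g):=\alpha f(g)+\gamma(1-\gamma)g.
\end{equation}
In terms of $D:=\partial_\tau-z\partial_z$ and $R:=(D+\gamma)g$ this is the system
\begin{equation}
\label{eq_sys}
(D+\gamma-1)R-g_{zz}=-N(g),\qquad (D+\gamma-1)g_z-R_z=0.
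\end{equation}

Inside the cone we write $z=\cosh(\xi/\sqrt\alpha)$ and $s(\xi):=\sqrt\alpha\sinh(\xi/\sqrt\alpha)$. Then Eq.~(\ref{eq_g}) becomes
$$ \mathcal{D}g+f(g)=0,\qquad \mathcal{D}:=\partial_\xi^2+\frac{s'}{s}(\eta-2\partial_\tau)\partial_\xi+\frac1\alpha(\partial_\tau^2-\eta\partial_\tau). $$
Multiplying Eq.~(\ref{eq_g}) by $g_z$ and averaging, we find
\begin{equation}
\label{eq_H}
\alpha\,\partial_zH=\eta\av{g_zDg},\qquad H:=\frac12\|g_\xi\|^2-\frac{1}{2\alpha}\|g_\tau\|^2+\av{F(g)}.
\end{equation}
For $\eta=0$, $H$ is proportional to the mean energy flux through the cone $z=\mathrm{const}$. For self--similar solutions it reduces to the first integral of Kavian and Weissler (Ref.~\onlinecite{KaW}).

\subsection{The Approximate Solution}
The ODE solution is $Q(\xi):=\cosh^{-\alpha}(\xi/\sqrt\alpha)$, and $Q''+f(Q)=\eta Q$. We introduce three parameters
\begin{equation}
\label{eq_box}
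n\in[n_0,2n_0],\qquad \beta\in[\tfrac25,\tfrac12],\qquad a\in[\tfrac12,2],\qquad\mbox{where } n_0:=\alpha^{1/5}.
\end{equation}
For $|\xi|\leq4n$ we have $Q=e^{-\xi^2/2+o(1)}$ and $f'(Q)=3-\xi^2+o(1)$, the latter in $C^3$. We define
$$ V(\xi):=f'\big(Q(\min\{\xi,|\xi-2n|,n\})\big),\qquad \eps:=Q(n),\qquad \mu:=n^\beta,\qquad A:=a\eps\sqrt{n/\mu}. $$
The potential $V$ is continuous, and it is smooth except at $n$ and $3n$. Note that $\eta\leq\eps^{10}$ and $A\leq 2\eps n^{3/10}$. The frequency $\omega>0$ is fixed by
$$ \omega^2/s(n)^2+V(n)=\mu^2. $$
Thus $\omega^2=n^2(n^2+\mu^2+O(1))$, $\omega=n^2+O(n)$ and $\omega^2/\alpha\asymp n^{-1}$.

Let $\chi$ be a translate of a fixed smooth cut--off, with $\chi=1$ below $n+\frac12$ and $\chi=0$ above $n+1$. Our ansatz is $g=G+h$ with
$$ G(\xi):=\chi(\xi)Q(\xi)-\chi(|\xi-2n|)Q(\xi-2n). $$
The equation for $h$ is $\mathcal{D}h+Vh=S(h)$, where $S(h):=Vh-f(G+h)-\mathcal{D}G$. We set $\xi_1:=3n+2$, $\xi_2:=3n+3$, $\ell:=n^{-1}\log^2n$ and
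$$ Z_1:=[n-\ell,n+\ell],\qquad Z_2:=[3n-\ell,\xi_2]. $$
In what follows $K$ is a fixed number, to be chosen in Proposition \ref{prop_apriori}. It affects how large $d$ must be, but not the implied constants.

\begin{lemma}
\label{lem_source}
If $|h|\leq n^K\eps$, then on $[0,\xi_2]$
$$ |S(h)|\lesssim \eps n^{-10}+\log^2n\,\big(|h|1_{Z_1\cup Z_2}+\eps1_{Z_1}\big). $$
\end{lemma}

\begin{proof}
Outside $Z_1\cup Z_2$, one of $Q_1:=Q(\xi)$, $Q_2:=Q(\xi-2n)$ is at least $\eps e^{\frac12\log^2n}$ and the other is at most $\eps e^{-\frac12\log^2n}$. There the claim follows from Taylor expansion about the larger one, since $|f''(y)|\lesssim1/|y|$ for $|y|\leq2$.

Next, $|f'(y)-f'(\eps)|\lesssim|\log(|y|/\eps)|$ for $|y|\leq1$. Integration gives
\begin{equation}
\label{eq_log}
|f(y+h)-f(y)-f'(\eps)h|\lesssim|h|\log^2n+\eps n^{-10}\qquad\mbox{for }|y|,|h|\leq\eps e^{2\log^2n}.
\end{equation}
On $Z_1\cup Z_2$ we also have $|V-f'(\eps)|\lesssim\log^2n$, so it remains to estimate $\mathcal{D}G+f(G)$. On $Z_2$ this is $O(\eps e^{-n/4})$. On $Z_1$ it equals $f(Q_1-Q_2)-f(Q_1)+f(Q_2)+O(\eta)$, which is $O(\eps\log^2n)$ by Eq.~(\ref{eq_log}) and $\min\{Q_1,Q_2\}\leq\eps$.
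\end{proof}

\subsection{Truncation and an Estimate Near the Center}
Fix $J\geq4$ and $L\geq7n_0$, and let $\Pi$ be the projection onto the modes $|j|\leq J$. For $\theta\in[0,1]$ we consider the \emph{truncated problem} for $h=\Pi h$,
\begin{gather}
\label{eq_trunc}
\mathcal{D}h+Vh=\theta\,\Pi S(h)\quad\mbox{on }(0,L)\setminus\{n,2n\},\\
\label{eq_cond}
h(\cdot,L)=0,\qquad h_0'(2n)=0,\qquad h_1(n)=A.
\end{gather}
We require $h$ to be \emph{regular}, i.e.\ $h_\xi=O(\xi)$ as $\xi\to0$, with a constant that may depend on $h$. All $h_j$ and $h_j'$ are continuous, with two exceptions: $h_0$ may jump by $\nu_0\in\mathbb{R}$ at $2n$, and $h_1'=\overline{h_{-1}'}$ may jump by $\nu_1\in\mathbb{C}$ at $n$. The parameters (\ref{eq_box}) will be used to remove these jumps. We call a solution \emph{admissible} if $\sup|h|\leq n^K\eps$. All estimates will be uniform in $J$, $L$ and $\theta$.

For $\xi\geq3n+1$ we have $g=h$ and $\mathcal{D}g+\Pi f_\theta(g)=0$, where $f_\theta(g):=\theta f(g)+(1-\theta)V(n)g$. In this region $F$, $N$ and $H$ are understood to be formed with $f_\theta$. Averaged identities are unaffected by $\Pi$, since our multipliers lie in its range. Let $z_1,z_L$ correspond to $\xi_1,L$ and set $\mathcal{E}:=\|g\|^2+\|Dg\|^2+\|g_z\|^2$.

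\begin{lemma}
\label{lem_center}
An admissible solution satisfies $H(\xi_1)\geq0$ and, for $z\in[z_1,z_L]$,
$$ z\mathcal{E}(z)+\sup_\tau|g(\tau,z)|^2+\int_{z_1}^{z_L}\|g\|^2dz\lesssim n^C\mathcal{E}(z_1). $$
\end{lemma}

\begin{proof}
Since $|g|^{2/\alpha}\leq1-\frac{n^2}{2\alpha}$, we have $F(g)\leq0$ and $g^2\leq-gN(g)\leq\alpha^2g^2$. Inserting $g_\tau=Dg+zg_z$ in Eq.~(\ref{eq_H}) gives
$$ \alpha\,\partial_z(z^\eta H)=\eta z^{\eta-1}\Big(\alpha\av{F(g)}-\tfrac12\|g_z\|^2-\tfrac12\|Dg\|^2\Big)\leq0. $$
As $H(L)=\frac12\|g_\xi\|^2\geq0$, the first claim follows.

Set $M(g):=-\int_0^gN$, $e:=\frac12(\|R\|^2+\|g_z\|^2)$ and $\mathcal{M}:=z(e-\av{M(g)})+\av{Rg_z}$. Multiplying the equations (\ref{eq_sys}) by $R$ and $g_z$ yields the Morawetz identity
$$ \partial_z\mathcal{M}=-\eta e-\av{M(g)}+\gamma\av{gN(g)}\leq-\tfrac12\|g\|^2. $$
At $z_L$ we have $\mathcal{M}\geq(z-1)e\geq0$. With $I:=z\|g\|^2$ and $\mathcal{M}_1:=\mathcal{M}(z_1)$ it follows that
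$$ \int_{z_1}^{z_L}I\,\frac{dz}{z}\leq2\mathcal{M}_1,\qquad ze\leq\frac{z}{z-1}(\mathcal{M}_1+\alpha^2I)\lesssim\alpha^3(\mathcal{M}_1+I). $$
Moreover, $z\partial_zI=(1+2\gamma)I-2z\av{gR}=O(\alpha^3(\mathcal{M}_1+I))$. Hence $\mathcal{M}_1+I$ varies by a bounded factor when $\log z$ varies by $\alpha^{-3}$, and the integral bound implies $I\lesssim\alpha^3\mathcal{M}_1+I(z_1)$. This bounds $z\mathcal{E}$. Finally, $\sup_\tau|g|^2\lesssim\|g\|^2+\|g\|\|g_\tau\|\lesssim z\mathcal{E}$.
\end{proof}

\section{Analysis of the Mode Equations}

\subsection{Liouville--Green Variables}
Let $S_j$ be the Fourier coefficients of the right--hand side of Eq.~(\ref{eq_trunc}). For $j\geq1$ we substitute $h_j=s^by$ with $b:=ij\omega-\frac\eta2$ and obtain
\begin{equation}
\label{eq_mode}
y''+qy=s^{-b}S_j,\qquad q=k^2+\frac{1}{4s^2}-\frac{\eta^2}{4\alpha},\qquad k^2:=\frac{(j\omega-i\gamma)^2}{s^2}+V.
\end{equation}
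We choose the root with $\Re k>0>\Im k$. For a solution of the homogeneous equation we define
$$ Y_\pm:=k^{-1/2}\Big(y'+\frac{k'}{2k}y\pm iky\Big),\qquad \zeta:=\frac{Y_+}{Y_-},\qquad E:=\frac{q-k^2}{k}+k^{-1/2}(k^{-1/2})''. $$
Then $y=k^{-1/2}(Y_+-Y_-)/(2i)$ and
\begin{equation}
\label{eq_LG}
Y_\pm'=\pm ikY_\pm+\tfrac i2E\,(Y_+-Y_-),\qquad \zeta'=2ik\zeta-\tfrac i2E\,(1-\zeta)^2.
\end{equation}
At a corner of $V$, the first equation holds with a point mass $-[V']/(4k^3)$ in $E$, where $[V']$ is the jump of $V'$. The Wronskian of two solutions is $(Y_+\tilde Y_--Y_-\tilde Y_+)/(2i)$. Since $\Re(2ik)=2|\Im k|$, the reflection coefficient $\zeta$ is damped towards the left and $1/\zeta$ is damped towards the right.

\subsection{The Oscillatory Range}
Let $\varphi_j$ be the regular solution of the homogeneous equation for $h_j$ with $\varphi_j(0)=1$, and set $y^L:=s^{-b}\varphi_j$.

\begin{lemma}
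\label{lem_osc}
Let $I=(0,\xi_2]$ if $j\geq4$ and $I=(0,n/2]$ if $1\leq j\leq3$. On $I$ we have $|\varphi_j|\asymp1$, and $y^L$ has $\zeta=O(j^{-1}n^{-2})$. For $\xi\leq\sqrt n$ we have $|\varphi_j|=1+o(1)$. Furthermore, for $\xi'\leq\xi$ in $\overline I$,
\begin{equation}
\label{eq_osc}
\Big|\frac{h_j}{\varphi_j}(\xi)-\frac{h_j}{\varphi_j}(\xi')\Big|\lesssim\frac{1}{jn}\int_0^\xi|S_j|,\qquad
\Big|h_j'-\frac{\varphi_j'}{\varphi_j}h_j\Big|(\xi)\lesssim\int_0^\xi|S_j|.
\end{equation}
\end{lemma}

\begin{proof}
On $I$ we have $|V|s^2\leq(\frac9{16}+o(1))j^2\omega^2$, so $|k|\asymp\Re k\asymp j\omega/s$. The term $1/(4s^2)$ in $q$ cancels the singular part of $k^{1/2}(k^{-1/2})''$. This leaves $|E|\lesssim s/(jn^4)$, together with point masses of size $O(j^{-3}n^{-2})$. Moreover, $|\Im k|=\gamma s'/s+O(1/n)$, so the linear part of the equation for $\zeta$ has a propagator of size $(s(\xi)/s(\xi'))^{2\gamma}$. Regularity implies that $\zeta$ vanishes to second order at $0$. Integrating Eq.~(\ref{eq_LG}) from $0$ gives the bound on $\zeta$, and $Y_-'=(-ik+O(E))Y_-$ gives the bounds on $\varphi_j$.

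Variation of constants yields
$$ (h_j/\varphi_j)'=(y^L)^{-2}\int_0^\xi y^Ls^{-b}S_j, $$
which implies the second estimate in (\ref{eq_osc}). On any compact subinterval of $I$, let $\tilde y$ be a homogeneous solution with $\tilde Y_-=0$ at the left endpoint. Then $\tilde Y_-/\tilde Y_+=o(1)$ throughout, so the Wronskian satisfies $|W|\asymp|ky^L\tilde y|$. Thus $(y^L)^{-2}$ has the primitive $\tilde y/(Wy^L)$, of size $|k|^{-1}|y^L|^{-2}\lesssim1/(jn)$. The first estimate follows by Fubini's theorem.
\end{proof}

We set $m_j^2:=j^2\omega^2/\alpha-V(n)\asymp n^2+j^2/n$. Let $j\geq4$, $\xi\in\{n,\xi_1\}$ and $\Omega:=j\omega s'/s$. Lemma \ref{lem_osc} gives $\varphi_j'/\varphi_j=i(\Omega-\Re k)+O(1/n)$. Since $\Omega^2-(\Re k)^2=m_j^2+o(1)$ and $\Re k\geq c\Omega$, we conclude that
\begin{equation}
\label{eq_out}
|h_j'|\leq(1-c)m_j|h_j|+C\int_0^{\xi_1}|S_j|\qquad\mbox{at }\xi=n\mbox{ and }\xi=\xi_1,\quad j\geq4.
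\end{equation}

The mode $j=1$ remains oscillatory up to $\xi=n$, where it is partly reflected by the corner of $V$. From now on, values of $\zeta$ at $n$ are formed with $k'(n+)$.

\begin{lemma}
\label{lem_left}
Let $j=1$. Then $|\varphi_1|^2\asymp n/|k|$ on $[n/2,n]$, and the coefficient $\zeta$ of $y^L$ at $n$ is
$$ \zeta^L=\big(\tfrac i2+o(1)\big)n^{1-3\beta}. $$
\end{lemma}

\begin{proof}
On $[n/2,n)$ we have $|k|^2\asymp\mu^2+n(n-\xi)$, $\int|\Im k|\lesssim1$ and $|E|\lesssim n^2|k|^{-5}$. Hence $\int|E|\lesssim n\mu^{-3}\leq n^{-1/5}$ and $\zeta=O(n\mu^{-3})$, which gives the first claim. Now write Eq.~(\ref{eq_LG}) for $\zeta$ in Duhamel form and integrate the term that does not contain $\zeta$ by parts. The supremum and the variation of $E/k$ are $O(n^2\mu^{-6})$, so in fact $\zeta=O(n^2\mu^{-6})$ to the left of $n$. Finally, $[V']=(4+o(1))n$ and $k(n)=(1+o(1))\mu$. The point mass of $E$ at $n$ is therefore $-(1+o(1))n\mu^{-3}$.
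\end{proof}

\subsection{Modes With a Turning Point}
For $j=1,2,3$ the function $\Re k^2$ has exactly one zero $\xi_*$ in $(0,\xi_2]$. It is given by
$$ (1+\sqrt2+o(1))n,\qquad(1+\sqrt3+o(1))n,\qquad 3n+(\tfrac32+o(1))\mu^2/n, $$
respectively. In each case $n^{-1}(k^2)'(\xi_*)$ tends to a negative constant, and the distance from $\xi_*$ to the corners of $V$ is much larger than $n^{-1/3}$. For $\xi\geq n/2$ we have $\Im k^2=O(1)$. For $j=2,3$ we have $|\Re k^2|\asymp n|\xi-\xi_*|$ on $[n/2,\xi_2]$. For $j=1$ this holds on $[2n,\xi_2]$, and
\begin{equation}
\label{eq_k1}
\Re k^2(n+x)=\frac{n^2\mu^2+x^2(2n^2-x^2)}{(n+x)^2}+O(1),\qquad \Im k^2(n+x)=-\frac{(1+o(1))n^2}{(n+x)^2}
\end{equation}
for $0\leq x\leq2n$. In all three cases $|\Im k|\gtrsim\sqrt n$ on $[\xi_1-\frac14,\xi_2]$.

Let $y^R$ be a nonzero homogeneous solution vanishing at $\xi_2$. We denote by $\Gamma_j$ the Green function of Eq.~(\ref{eq_mode}) with a Dirichlet condition at $\xi_2$. For $j=2,3$ it is taken on $(0,\xi_2)$ with regularity at $0$. For $j=1$ it is taken on $(n,\xi_2)$ with a Dirichlet condition at $n$.

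\begin{lemma}
\label{lem_green}
These Green functions exist. With $\hat k:=|k|+n^{1/3}$ and $\xi,\xi'\geq n/2$ in their domain,
$$ |\Gamma_j(\xi,\xi')|+\frac{|\partial_\xi\Gamma_j(\xi,\xi')|}{\hat k(\xi)}\lesssim\hat k(\xi)^{-1/2}\hat k(\xi')^{-1/2}\exp\Big(-\Big|\int_\xi^{\xi'}|\Im k|\Big|\Big). $$
Off the diagonal, a derivative in $\xi'$ costs a factor $\hat k(\xi')$. For $j=1$, the coefficient $\zeta^R$ of $y^R$ at $n$ has a logarithm that is continuous in $(n,\beta)$ and satisfies
$$ \Re\log\zeta^R=-\Big(\frac{1-\beta}{\sqrt2}+o(1)\Big)\log n,\qquad \Im\log\zeta^R=-(c_*+o(1))n^2 $$
with an absolute constant $c_*>0$.
\end{lemma}

\begin{proof}
Fix a large constant $\Lambda$ and set $\xi_\pm:=\xi_*\pm\Lambda n^{-1/3}$. Let $\xi_0=n$ for $j=1$ and $\xi_0=n/2$ otherwise. The integral of $|E|$ over $(\xi_0,\xi_-]\cup[\xi_+,\xi_2]$ is $O(\Lambda^{-3/2})+o(1)$. For $j=1$ we use here that $|k|\asymp\mu+x$, $|(k^2)'|\lesssim1+x$ and $|(k^2)''|\lesssim1$ for $0<x\leq n$, so that $(n,2n]$ contributes $O(\mu^{-2})$.

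We follow $y^R$ to the left, starting from $\zeta(\xi_2)=1$. Eq.~(\ref{eq_LG}) gives $\zeta(\xi_+)=O(\Lambda^{-3/2})+o(1)$. In the variable $n^{1/3}(\xi-\xi_*)$ the equation converges locally uniformly to a real Airy equation. The bound on $\zeta(\xi_+)$ holds for every large $\Lambda$, so a multiple of $y^R$ converges to the decaying Airy function. This function is real. Consequently, $\zeta(\xi_-)$ converges to a number $\zeta_\Lambda$ of modulus one, and $|Y_-(\xi_-)|$ and $|Y_-(\xi_+)|$ are comparable. Continuing to the left, $\zeta$ stays bounded and
\begin{equation}
\label{eq_zetaR}
\zeta(\xi_0)=e^{-2i\int_{\xi_0}^{\xi_-}k}\Big[\zeta_\Lambda+o(1)+O\Big(\int_{\xi_0}^{\xi_-}|E|e^{T}\Big)\Big],\qquad T(\xi):=2\int_\xi^{\xi_-}|\Im k|.
\end{equation}
For $j=2,3$ we have $T=O(1)$, independently of $\Lambda$. For $j=1$ this holds on $\xi\geq2n$, and Eq.~(\ref{eq_k1}) gives
$$ T(n)=\big(\tfrac1{\sqrt2}+o(1)\big)\log(n/\mu),\qquad\mbox{whence}\quad \mu^{-2}e^{T(n)}=o(1). $$
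In all cases the bracket in Eq.~(\ref{eq_zetaR}) lies within $\frac12$ of $\zeta_\Lambda$ once $\Lambda$ is large. This proves the claims on $\zeta^R$, with $c_*=2\int_0^{\sqrt2}\frac{x\sqrt{2-x^2}}{1+x}dx$. It also shows that $|\zeta(\xi_0)|\asymp1$ for $j=2,3$.

Normalize $y^R$ by $Y_-(\xi_0)=1$. The above shows that
\begin{equation}
\label{eq_yR}
|y^R|+\hat k^{-1}|(y^R)'|\lesssim\hat k^{-1/2}e^{-\int_{\xi_0}^\xi|\Im k|}.
\end{equation}
Normalize the solution with the left boundary condition in the same way. By Gronwall's inequality it obeys the same bound with the opposite sign in the exponent. At $\xi_0$ it has $Y_+=1$ if $j=1$, and $Y_+=o(1)$ if $j=2,3$. Twice the modulus of the Wronskian is therefore $|1-\zeta^R|$ or $|\zeta(\xi_0)|+o(1)$, and both are $\asymp1$.
\end{proof}

\subsection{Estimates for the Low Modes}
For an admissible solution we define $w(\xi):=\exp(-(\xi-\xi_1)_+\log^2n)$ and
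$$ \sigma:=\eps n^{-5}+\int_0^{\xi_2}w\,\|\theta\,\Pi S(h)\|\,d\xi. $$
The weight removes the influence of the boundary values at $\xi_2$.

\begin{lemma}
\label{lem_low}
For $0\leq j\leq3$ we have
$$ w|h_j|\lesssim n^{-1/3}\sigma\ \mbox{ on }Z_2,\qquad |h_j(\xi_1)|+n^{-1}|h_j'(\xi_1)|\lesssim n^{-1/2}\sigma. $$
For $j=0,2,3$ we have $|h_j|\lesssim\sigma$ on $[0,\xi_1]$ and $|h_j|+n^{-1}|h_j'|\lesssim n^{-1/3}\sigma$ on $Z_1$. For $j=1$ we have
$$ |h_1|\lesssim nA+\sigma\ \mbox{ on }[0,\xi_1],\qquad |h_1|\lesssim A+n^{-1/3}\sigma\ \mbox{ on }Z_1,\qquad h_1(0)=\frac{A}{\varphi_1(n)}+O(\sigma), $$
and $y=s^{-b}h_1$ satisfies
\begin{equation}
\label{eq_match}
y'(n-)=\frac{(y^L)'}{y^L}(n)\,y(n)+O(\sigma),\qquad y'(n+)=\frac{(y^R)'}{y^R}(n)\,y(n)+O(n^{1/6}\sigma).
\end{equation}
\end{lemma}

\begin{proof}
For $j=2,3$ and $\xi\geq n/2$, and for $j=1$ and $\xi\geq n$, we use Green's formula and Lemma \ref{lem_green}. Sources at $\xi'<n/2$ are covered by Lemma \ref{lem_osc}, which gives $|\Gamma_j(\xi,\xi')|\lesssim|\Gamma_j(\xi,n/2)|$. On $[\xi_1-\frac14,\xi_2]$ we have $\hat k\gtrsim\sqrt n$, and the kernel decays at the rate $c\sqrt n\gg\log^2n$. This absorbs the factor $w(\xi)/w(\xi')$. It also shows that the term containing $h_j(\xi_2)$ is $O(n^{K+C}\eps e^{-\log^2n})$ after multiplication by $w$, which is negligible. For $j=1$ there is the additional term $y(n)y^R/y^R(n)$. It is bounded by Eq.~(\ref{eq_yR}) and $|y^R(n)|\asymp\mu^{-1/2}$, and it is exponentially small on $Z_2$.

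For $j=2,3$ and $\xi<n/2$ we use Eq.~(\ref{eq_osc}). For $j=1$ and $\xi\leq n$ we repeat the proof of Eq.~(\ref{eq_osc}) with the bounds of Lemma \ref{lem_left}. This gives $h_1=A\varphi_1/\varphi_1(n)+O(\sigma/\mu)$ and the first part of Eq.~(\ref{eq_match}).

Finally, $s^{-\eta}(s^\eta h_0')'+Vh_0=S_0$. On $[\frac n2,\frac{3n}2]$ and $[\frac{5n}2,\xi_2]$ we have $-V\asymp n^2$. The Dirichlet Green function there is $O(n^{-1}e^{-cn|\xi-\xi'|})$ and each derivative costs a factor $n$. This gives the bounds on $Z_1$ and $Z_2$ as before. It remains to show that
$$ \sup_{[0,\xi_1]}|h_0|\lesssim|h_0(\xi_1)|+\int_0^{\xi_1}|S_0|. $$
Otherwise there is a sequence with $d\to\infty$ along which, after normalization, the left side is $1$ and the right side tends to $0$. Since $V\leq-1$ at distance at least $3$ from $\{0,2n\}$, points with $|h_0|\geq\frac12$ stay at bounded distance from this set. In the limit we obtain a nonzero bounded solution of $h''+(3-x^2)h=0$ on $x\geq0$ with $h'(0)=0$. But the bounded solutions are the multiples of $xe^{-x^2/2}$, a contradiction.
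\end{proof}

\section{The Solution Inside the Lightcone}

\subsection{A Priori Estimates}
Let $\zeta_\pm$ be the values of $\zeta$ formed from $y(n)$ and $y'(n\pm)$, where $y=s^{-b}h_1$. Then $\nu_1=0$ if and only if $\zeta_+=\zeta_-$.

\begin{proposition}
\label{prop_apriori}
There is an absolute constant $K$ such that admissible solutions satisfy $\sup|h|\leq\frac12n^K\eps$ and $|\nu_1|\leq1$. This remains true for $0\leq a\leq2$. If $\theta=1$ and the parameters lie in (\ref{eq_box}), then also
\begin{gather}
\label{eq_red}
\zeta_-=(1+o(1))\zeta^L,\qquad\zeta_+=(1+o(1))\zeta^R,\qquad\nu_0=2n^2\eps^2(1-a^2+o(1)),\\
\label{eq_cone}
|h_1(0)|\asymp\eps,\qquad\sum_{|j|\neq1}|h_j(0)|+\alpha^{-1/2}\|h_\tau(\cdot,0)\|=o(\eps),\qquad H(\xi_1)=o(\eps^2),
\end{gather}
and $\|g_\tau\|+\|g_z\|\lesssim n^C$ for $\xi\leq\xi_1$.
\end{proposition}

\begin{proof}
At $\xi_1$ we have $2F(h)\leq(V(n)+\log^2n)h^2$. Hence Lemma \ref{lem_center} gives
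$$ 0\leq2H(\xi_1)\leq\sum_j\Big(|h_j'(\xi_1)|^2-(m_j^2-\log^2n)|h_j(\xi_1)|^2\Big). $$
The modes $|j|\leq3$ contribute $O(n\sigma^2)$ by Lemma \ref{lem_low}. By Eq.~(\ref{eq_out}) and Minkowski's inequality, the others contribute at most $C\sigma^2-c\sum_{j\geq4}m_j^2|h_j(\xi_1)|^2$. Together with Eq.~(\ref{eq_osc}) and $m_j\lesssim jn$ this yields
\begin{equation}
\label{eq_high}
H(\xi_1)+\sum_{j\geq4}m_j^2\sup_{[0,\xi_2]}w^2|h_j|^2\lesssim n\sigma^2.
\end{equation}
Thus $\|h\|\lesssim A+n^{-1/3}\sigma$ on $Z_1$ and $w\|h\|\lesssim n^{-1/3}\sigma$ on $Z_2$. Lemma \ref{lem_source} now gives $\sigma\lesssim\eps n^{-5}+\log^2n\,(\ell(A+\eps)+n^{-1/3}\sigma)$, that is,
\begin{equation}
\label{eq_sigma}
\sigma\lesssim(A+\eps)n^{-1}\log^4n\lesssim\eps n^{-2/3}.
\end{equation}
In particular $n\sigma^2=o(\eps^2)$. Since $\sum m_j^{-2}\lesssim1$, we obtain $|h|+\|h_\tau\|\lesssim n^C\eps$ on $[0,\xi_1]$. Using Eq.~(\ref{eq_out}) we also get $\mathcal{E}(z_1)\lesssim n^C\eps^2$. By Lemma \ref{lem_center}, $\sup|h|\lesssim n^{C_0}\eps$ on $[0,L]$ with $C_0$ independent of $K$, and we take $K=C_0+1$. The bound on $\nu_1$ follows from Eq.~(\ref{eq_match}).

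Now let $\theta=1$ and $a\geq\frac12$. Eq.~(\ref{eq_cone}) follows from Lemma \ref{lem_low}, Eq.~(\ref{eq_high}), $|\varphi_1(n)|\asymp\sqrt{n/\mu}$ and $\omega^2/\alpha=o(1)$. By Eqs.~(\ref{eq_match}) and (\ref{eq_sigma}), $\zeta_--\zeta^L$ and $\zeta_+-\zeta^R$ are $O(n^{1/6}\sigma/(\mu A))=O(1/n)$. Since $|\zeta^L|,|\zeta^R|\gtrsim n^{-1/2}$, the first two parts of Eq.~(\ref{eq_red}) follow.

For $B:=R-g_z=g_\tau+\gamma g-(z+1)g_z$, the system (\ref{eq_sys}) gives
$$ (z-1)\partial_z\|B\|+(1-\gamma)\|B\|\leq\|N(g)\|\lesssim\alpha^2. $$
By regularity $B$ is bounded at $z=1$, and its two jumps are $O(n^C)$. Hence $\|g_z\|\lesssim n^C$ on $[0,\xi_1]$. By Eq.~(\ref{eq_H}), $H$ is therefore constant up to $O(\eta n^C)=o(\eps^2)$ on each of $(0,n)$, $(n,2n)$ and $(2n,\xi_1)$. At $2n$ we have $g=-1+o(1)$, so $H$ jumps by $-(1+o(1))\nu_0$. Consequently,
$$ (1+o(1))\nu_0=H(n+)+o(\eps^2). $$

To compute $H(n+)$, note that $G(n)=0$ and $G'(n)=-(2+o(1))n\eps$. By Eq.~(\ref{eq_log}), $\av{F(g)}=\frac12V(n)\|h\|^2+O(A^2\log^2n)$ at $n$. Lemma \ref{lem_low} and Eqs.~(\ref{eq_out}), (\ref{eq_high}) then show that
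$$ H(n+)=2n^2\eps^2+|h_1'(n+)|^2-m_1^2A^2+o(n^2\eps^2). $$
With $\Omega=\omega s'(n)/s(n)=(1+o(1))n$ we have $m_1^2=\Omega^2-\mu^2$. Since $\zeta_+=o(1)$, we also have $h_1'(n+)=A(i(\Omega-\mu)+o(\mu))$. Therefore
$$ |h_1'(n+)|^2-m_1^2A^2=-(2+o(1))n\mu A^2=-(2+o(1))a^2n^2\eps^2, $$
which completes Eq.~(\ref{eq_red}).
\end{proof}

\subsection{Removal of the Jumps}

\begin{proposition}
\label{prop_in}
For some parameters in (\ref{eq_box}) there is a continuous periodic function $g$ on $z\geq1$ that solves Eq.~(\ref{eq_g}) weakly for $z>1$ and satisfies
\begin{equation}
\label{eq_bounds}
|g-G|\leq n^K\eps,\qquad\sup_{z>1}z\mathcal{E}(z)+\int_1^\infty\|g\|^2dz<\infty.
\end{equation}
Its trace is $g(\tau,1)=1+\sum_jc_je^{ij\omega\tau}$, where $\delta:=2|c_1|\asymp\eps$ and
\begin{equation}
\label{eq_trace}
\sum_{|j|\geq2}|c_j|=o(\delta),\qquad\sum_jj^2|c_j|^2\lesssim n\delta^2,\qquad c_0=-\big(\tfrac34+o(1)\big)\delta^2.
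\end{equation}
\end{proposition}

\begin{proof}
Fix $J,L$ and modify $f$ outside $[-2,2]$ so that it is globally Lipschitz. The regular initial value problem for Eq.~(\ref{eq_trunc}) is a Volterra system with bounded kernel, because the integrating factors $s^{-2b}$ have nondecreasing modulus. Thus $h$ is determined by $\mathbf{v}:=(h(\cdot,0),\nu_0,\nu_1)\in\mathbb{R}^{2J+4}$. The conditions (\ref{eq_cond}) form a continuous system $\mathbf{F}(\theta,\mathbf{p},\mathbf{v})=0$ of $2J+4$ real equations, where $\mathbf{p}:=(a,\beta,n)$.

By Proposition \ref{prop_apriori}, the zeros in the open set $\mathcal{O}:=\{\sup|h|<n^K\eps\}$ form a compact set. Hence the Brouwer degree of $\mathbf{F}(\theta,\mathbf{p},\cdot)$ on the slices of $\mathcal{O}$ does not depend on $(\theta,\mathbf{p})$. For $\theta=0$ the map is affine. Its linear part is injective, since a kernel element scaled to $\sup|h|=n^K\eps$ would contradict Proposition \ref{prop_apriori} with $a=0$. Letting $a$ increase from $0$ shows that the unique zero lies in $\mathcal{O}$. So the degree is $\pm1$.

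On the compact set of zeros with $\theta=1$ we define the continuous functions
$$ \Phi_1:=\nu_0,\qquad\Phi_2+i\Phi_3:=\log\zeta_+-\log\zeta_-+2\pi im. $$
The branches are those provided by Eq.~(\ref{eq_red}) and Lemmas \ref{lem_left} and \ref{lem_green}, and $m$ is an integer with $2\pi m=2c_*n_0^2+O(1)$. These functions have opposite signs on opposite faces of the box (\ref{eq_box}):
\begin{itemize}
\item $\Phi_1$ is positive for $a=\frac12$ and negative for $a=2$,
\item $\Phi_2=(3\beta-1-\frac{1-\beta}{\sqrt2}+o(1))\log n$ is negative for $\beta=\frac25$ and positive for $\beta=\frac12$,
\item $\Phi_3=c_*(2n_0^2-n^2)+o(n^2)$ is positive for $n=n_0$ and negative for $n=2n_0$.
\end{itemize}
Extend $\Phi$ continuously by Tietze's theorem and let $\mathbf{p}^0$ be the center of the box. Deform $\Phi_i$ linearly to $\pm(p_i-p_i^0)$, with the matching signs. No zero of $(\mathbf{F}(1,\cdot,\cdot),\Phi)$ meets a face during this deformation. The degree of this map in the variables $(\mathbf{v},\mathbf{p})$ is therefore $\pm1$, and we obtain an admissible solution with $\theta=1$ and $\nu_0=\nu_1=0$.

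For this solution $H$ has no jumps, so $H(0)=H(\xi_1)+o(\eps^2)=o(\eps^2)$. We have $g_\xi=0$ at $\xi=0$, and $F(1)=\eta/2$, $f(1)=1+\eta$, $f'(1)=3+o(1)$. With Eq.~(\ref{eq_cone}) this gives
$$ H(0)=h_0(0)+3|h_1(0)|^2+o(\eps^2), $$
and Eq.~(\ref{eq_trace}) holds with $c_j=h_j(0)$.

Finally, let $J,L\to\infty$ along a sequence for which $\mathbf{p}$ converges. By Proposition \ref{prop_apriori} and Lemma \ref{lem_center}, the bounds (\ref{eq_bounds}) hold uniformly. The bounds on $\|g_\tau\|$ and $\|g_z\|$ imply local equicontinuity on $z\geq1$. A subsequence converges locally uniformly, and the limit has all the stated properties.
\end{proof}

\section{The Solution Outside the Lightcone}

\subsection{Continuation Beyond the Blow Up Time}

\begin{proposition}
\label{prop_out}
There are $z_0\in(0,\frac12)$ and a bounded continuous periodic weak solution $g\geq\frac12$ of Eq.~(\ref{eq_g}) on $-z_0\leq z\leq1$ with the trace of Proposition \ref{prop_in}. It has the form $\psi=\psi_0(\frac{r-t}2)+\psi_1$, where $\psi_0(r):=r^\gamma g(\log r,1)$ and $r^{1-\gamma}\nabla_{t,r}\psi_1$ is bounded.
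\end{proposition}

\begin{proof}
We write $P:=z^{-\alpha}$ for the ODE solution.

\emph{Step 1: Barriers.}
With $z=\cos x$, solutions independent of $\tau$ satisfy $g''+\eta\cot x\,g'=\alpha f(g)$. Let $g^+$ and $g^-$ be the regular solutions with values $1-\delta^2/4$ and $1-\delta^2$ at $x=0$. They are increasing. Moreover,
$$ \big(\sin^\eta x\,P^2(g^\pm/P)'\big)'=\alpha(\alpha+1)\sin^\eta x\,Pg^\pm\big((g^\pm)^{2/\alpha}-P^{2/\alpha}\big), $$
so $g^\pm\leq g^\pm(0)P$ for $x<\pi/2$. Suppose $g=g^\pm$ is unbounded as $x\to\pi/2$. The energy inequality $g'^2\leq2\alpha(F(g)-F(g(0)))$ gives $\limsup|(g^{-1/\alpha})'|\leq1$. Hence $\liminf g/P\geq1$, a contradiction. Thus both barriers exist on some interval $-z_0\leq z\leq1$.

\emph{Step 2: The characteristic problem.}
We now put $z=\cos(\xi/\sqrt\alpha)$ and $s=\sqrt\alpha\sin(\xi/\sqrt\alpha)$. For $\xi\leq2n$ we have $P=e^{\xi^2/2+o(1)}$ and $f'(P)=3+\xi^2+o(1)$. For $g\geq\frac12$ we have $N'(g)\geq\alpha(3-2\log2+o(1))>0$. We modify $N$ outside $[\frac12,2P|_{\xi=2n}+\max g^\pm]$ so that it is nondecreasing and globally Lipschitz. The solution will take values in this interval.

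We solve Eq.~(\ref{eq_psi}) in the form
\begin{equation}
\label{eq_goursat}
\psi(t,r)=\psi_0\big(\tfrac{r-t}2\big)+\frac12\iint r'^{\gamma-2}N(g)\,dt'dr',
\end{equation}
where the integral extends over $0<r'+t'<r+t$, $r'-t'>r-t$. It converges because $\gamma<1$. As an operator on functions of $(\tau,z)$, the integral is positive and commutes with translations in $\tau$. On functions of $z$ alone it is a Volterra operator in $x$ with bounded kernel. Hence Picard iteration gives a unique bounded continuous solution on $[-z_0,1]$. It is periodic and has the stated form. The functions $P$ and $g^\pm$ satisfy the same integral equation with their own traces.

On $\xi\leq2n$ the linearization about $P$ is
$$ \mathcal{L}:=\partial_\xi^2+\frac{s'}s(\eta-2\partial_\tau)\partial_\xi-\frac1\alpha(\partial_\tau^2-\eta\partial_\tau)-f'(P). $$
Let $\mathcal{G}$ be its inverse with zero trace, constructed by the same iteration. The future normal derivative $r\partial_t+t\partial_r$ of $r^\gamma h$ equals $r^\gamma\mathfrak{n}h$, where $\mathfrak{n}h:=sh_\xi-z(h_\tau+\gamma h)$. We write $h\preceq\tilde h$ if $h\leq\tilde h$ and $\mathfrak{n}h\leq\mathfrak{n}\tilde h$. The domain of integration in Eq.~(\ref{eq_goursat}) grows in future causal directions, and $N'(P)>0$. Therefore $S\geq0$ implies $0\preceq\mathcal{G}S$.

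\emph{Step 3: The linear modes.}
In this proof, $\varphi_je^{ij\omega\tau}$ denotes the regular solution of $\mathcal{L}h=0$ with $\varphi_j(0)=1$. A direct computation gives
\begin{equation}
\label{eq_super}
\mathcal{L}P=-(2+o(1))P,\qquad\mathcal{L}P^{-1}=-(4+o(1))P^{-1}.
\end{equation}
Thus $v:=\varphi_0/P$ satisfies $(s^\eta P^2v')'=(2+o(1))s^\eta P^2v$, so $0\leq v'\lesssim v/(1+\xi)$. It follows that $P\leq\varphi_0\leq n^CP$, and that $\mathfrak{n}\varphi_0\geq\mathfrak{n}P\geq P$ at $\xi=2n$.

For $j\geq1$, the function $y=s^{-b}\varphi_j$ solves the homogeneous Eq.~(\ref{eq_mode}) with the new $s$ and with $V$ replaced by $-f'(P)+\eta^2/(2\alpha)$. The proof of Lemma \ref{lem_osc} applies on $(0,n/2]$. It gives $|\varphi_j|\lesssim1$ there, and $|\varphi_j|=1+o(1)$ for $\xi\leq\sqrt n$. On $[n/2,2n]$ set $\rho:=(|\Re q|+n)^{1/2}$. The logarithmic derivative of $\rho^2|y|^2+|y'|^2$ is at most
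$$ 2|\rho'|/\rho+|q-\rho^2|/\rho\leq2|\rho'|/\rho+2(\xi^2-n^4/\xi^2)_+^{1/2}+C\sqrt n. $$
Since $\Re q$ is monotone, $\int|\rho'|/\rho\lesssim\log n$. Hence, uniformly in $j$,
$$ |\varphi_j(\xi)|+j^{-1}|\varphi_j'(\xi)|\leq\exp\Big(\int_{n/2}^\xi(\xi'^2-n^4/\xi'^2)_+^{1/2}d\xi'+o(n^2)\Big). $$
The integrand vanishes for $\xi'\leq n$, so the right side is at most $e^{-cn^2}P$ on $[n/2,2n]$. At $\xi=2n$ it is even at most $e^{-cn^2}\eps P$, because $\eps P=\exp(\int_n^{2n}\xi'd\xi'+o(1))$ there. By Eq.~(\ref{eq_trace}), the function $h^\mathrm{osc}:=\sum_{j\neq0}c_j\varphi_je^{ij\omega\tau}$ therefore satisfies
\begin{gather}
\label{eq_osc1}
|h^\mathrm{osc}|^2\leq(1+o(1))\delta^2+e^{-n/2}\delta^2P^2\qquad\mbox{for }\xi\leq2n,\\
\label{eq_osc2}
\sup_\tau|h^\mathrm{osc}|+\|\mathfrak{n}h^\mathrm{osc}\|\leq e^{-cn^2}\delta^2P\qquad\mbox{at }\xi=2n.
\end{gather}

\emph{Step 4: The second order terms.}
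For $h:=g-P$ we have
$$ h=h^\mathrm{osc}+c_0\varphi_0+\mathcal{G}S,\qquad S:=f(P+h)-f(P)-f'(P)h. $$
Assume that $|h-h^\mathrm{osc}|\leq2\delta^2\varphi_0$ up to some $\xi\leq2n$. Then $h=o(P)$, and $f''(y)=(2+o(1))/y$ in the relevant range. Eq.~(\ref{eq_osc1}) gives $0\leq S\leq(1+o(1))\delta^2P^{-1}+o(\delta^2)P$. By Eq.~(\ref{eq_super}) and positivity,
\begin{equation}
\label{eq_second}
0\preceq\mathcal{G}S\preceq\big(\tfrac14+o(1)\big)\delta^2(\varphi_0-P^{-1})+o(\delta^2)(\varphi_0-P),
\end{equation}
where the coefficients are nonnegative constants. This improves the assumption, which consequently holds up to $\xi=2n$. The same argument gives
$$ g^+=P-\tfrac14\delta^2\varphi_0+\mathcal{G}S^+,\qquad g^-=P-\delta^2\varphi_0+\mathcal{G}S^-,\qquad0\preceq\mathcal{G}S^\pm\preceq o(\delta^2)(\varphi_0-P). $$
At $\xi=2n$ both $P^{-1}$ and $\mathfrak{n}P^{-1}$ are $o(1)$. Since $c_0=-(\frac34+o(1))\delta^2$, we conclude that
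\begin{equation}
\label{eq_gap}
\tfrac15\delta^2P\preceq g^+-g+h^\mathrm{osc},\qquad\tfrac15\delta^2P\preceq g-g^--h^\mathrm{osc}\qquad\mbox{at }\xi=2n.
\end{equation}

\emph{Step 5: Comparison.}
Put $t=e^\varrho\sinh\vartheta$ and $r=e^\varrho\cosh\vartheta$. Then $\partial_t^2-\partial_r^2=e^{-2\varrho}(\partial_\vartheta^2-\partial_\varrho^2)$, $\partial_\vartheta=r\partial_t+t\partial_r$ and $z=-\tanh\vartheta$. The region between $\xi=2n$ and $z=-z_0$ is a strip of height $O(\log n)$. Consider the free waves that have the Cauchy data of $r^\gamma(g^+-g)$ and $r^\gamma(g-g^-)$ on $\xi=2n$. By d'Alembert's formula and Eqs.~(\ref{eq_osc2}), (\ref{eq_gap}) they are positive in the strip, since the contribution of $h^\mathrm{osc}$ is smaller than the main term by a factor $n^Ce^{-cn^2}$. The differences themselves solve linear wave equations with nonnegative, locally bounded potentials on the right--hand side, because $N$ is nondecreasing. By Picard iteration they are nonnegative. Thus $g^-\leq g\leq g^+$ in the strip, and the modification of $N$ has no effect.
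\end{proof}

\subsection{Finite Energy Solutions}
\label{sec_end}
From now on, constants may depend on $d$ and $p$.

\begin{proof}[Proof of Theorem \ref{thm}]
We join the functions of Propositions \ref{prop_in} and \ref{prop_out} and set $u^*:=\kappa r^{-\alpha}g$. The function $\psi$ is continuous across the characteristic line $z=1$ and locally $H^1$ on either side. Hence $(\partial_t+\partial_r)\psi$ has no singular part on this line. Since $\partial_t-\partial_r$ is tangent to it, Eq.~(\ref{eq_psi}) holds across the line.

On a compact time interval in $(-\infty,0)$ we have $r\asymp1/z$ near the center, and $dt\,dr=r^2dz\,d\tau$. Note also that $g$ is bounded and $(d+1)/\alpha\geq2$. Integrating over the interior of the cone and using Eq.~(\ref{eq_bounds}), we obtain
$$ \iint\Big(|\nabla_{t,x}u^*|^2+\frac{|u^*|^2}{r^2}\Big)dx\,dt\lesssim\int_1^\infty z^{\eta-1}\mathcal{E}\,dz<\infty,\qquad
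\iint|u^*|^{\frac{(p-1)(d+1)}2}dx\,dt\lesssim\int_1^\infty\|g\|^2dz<\infty. $$
By the first bound and a cut--off, $u^*$ also satisfies Eq.~(\ref{eq_nlw}) across $r=0$. Statement 1 is clear. Statement 2 follows from $c_1\neq0$ and continuity, since $g$ is close to $1$ near the cone and close to $-1$ at the interior point $\xi=2n$.

For almost every $t<0$ the data of $u^*$ lie in $H^1_\mathrm{loc}\times L^2_\mathrm{loc}$. After rescaling $u^*$ we may assume this for $t=-1$. We multiply these data by a cut--off that equals $1$ for $r\leq r_0$ and vanishes for $r\geq2r_0$. In the region $r\geq r_0/2+t+1$, $|t|\leq1$, the free evolution of $\psi$ is $O(r_0^\gamma)$. On functions of this size, the right--hand side of Eq.~(\ref{eq_psi}) has Lipschitz constant $O(r_0^{-2})$. For large $r_0$, a contraction argument gives a solution in this region which agrees with $u^*$ for $r\leq r_0-2$. Gluing it to $u^*$, we obtain a compactly supported distributional solution $u$ on $[-1,0)$. It extends past $t=0$ near every $x\neq0$.

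To prove continuity in time, let $q=\frac{2(d+1)}{d-1}$ and $X:=\dot H^{1/2}\times\dot H^{-1/2}$. The Strichartz estimate (Ref.~\onlinecite{Str}) states that
$$ \|v\|_{L^q_{t,x}}+\|(v,v_t)\|_{C_tX}\lesssim\|(v,v_t)(-1)\|_X+\|v_{tt}-\Delta v\|_{L^{q'}_{t,x}}. $$
On compact subintervals of $[-1,0)$ we have $|u|^{p-1}\in L^{(d+1)/2}$, and hence $u\in L^q$. The difference $v$ of two such solutions satisfies $|v_{tt}-\Delta v|\leq W|v|$ with $W\in L^{(d+1)/2}$, and $\frac1{q'}=\frac1q+\frac2{d+1}$. Subdividing the interval, we get $\|(v,v_t)\|_{C_tX}\lesssim\|(v,v_t)(-1)\|_X$. This proves uniqueness. Now apply the estimate to $v=u(t,x+y)-u(t,x)$ and integrate its square against $|y|^{-d-1}dy$. By Plancherel's theorem and dominated convergence, $(u,u_t)$ is continuous in $H^1\times L^2$. Since $r_0$ is arbitrarily large and $u^*$ is discretely self--similar, $u^*$ has the stated regularity as well.

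Finally, by continuity and scaling, the region $r\leq|t|$ contributes $O(|t|^{-\eta})$ to $\|\nabla_{t,x}u(t)\|_{L^2}^2$. The trace $g(\cdot,1)$ is locally $H^1$. Hence, by Proposition \ref{prop_out}, each dyadic shell of radius $r\geq|t|$ contributes $O(r^{-\eta})$. This is the upper bound in statement 3. The lower bound follows from Hardy's inequality and $g\geq\frac12$ outside the cone.
\end{proof}

\end{document}
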